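\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Locally Hamiltonian equations without periodic solutions]{The Calabi invariant and locally Hamiltonian equations without one-periodic solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension at least $14$ we construct a closed symplectic manifold on which every closed $1$-form has a zero, and which nevertheless carries a locally Hamiltonian equation with no one-periodic solution. Thus the Arnold conjecture for nonzero Calabi invariant fails even as an existence statement. We also determine which fundamental groups and which directions of the Calabi invariant occur for $C^0$-small equations without one-periodic solutions. For an integral class the condition is that its kernel be of type $FP_2$. The main step is a construction of closed symplectic $6$-manifolds with prescribed fundamental group and vanishing Novikov homology.
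\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first question about the periodic solutions of a dynamical system is whether there are any. We study this question for locally Hamiltonian systems on a closed connected symplectic manifold $(M^{2n},\om)$. Put $L_\om(V):=-\om(V,\cdot)$. An equation
\begin{equation}\label{eq:lham}
\frac{d}{dt}x(t)=V_t(x(t)),\qquad V_{t+1}=V_t,
\end{equation}
is {\it locally Hamiltonian} if all the forms $L_\om(V_t)$ are closed. Its flow $\varphi_t$ is a symplectic isotopy, and its one-periodic solutions correspond to the fixed points of $\varphi_1$. Its {\it Calabi invariant}, or flux, is
$$Cal:=\Big[\int_0^1L_\om(V_t)\,dt\Big]\in H^1(M,\R).$$

If the isotopy $\varphi_t$ is $C^1$-small, the fixed points of $\varphi_1$ are the zeros of a closed $1$-form in the class $Cal$. The Arnold conjecture, extended to nonzero Calabi invariant, predicts that every equation (\ref{eq:lham}) has at least as many one-periodic solutions as a closed $1$-form in this class must have zeros. Its homological form is a theorem of L\^e, which improves the results of L\^e--Ono \cite{LO} and Ono \cite{Ono}.

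\begin{proposition}[\cite{Le}]\label{prop:le}
If the contractible one-periodic solutions of (\ref{eq:lham}) are nondegenerate, their number is at least the sum of the Novikov Betti numbers over $\Q$ of the class $Cal$.
\end{proposition}

Barraud--Gadbled \cite{BG} went beyond homology. For small flux they generate the Novikov fundamental group by Floer moduli spaces. In the opposite direction, the bounds by the critical number and by the Morse number have recently been disproved for $Cal=0$ \cite{OA1,OA2,Jiao}, and Jiao--Yuan \cite{JY} have found Hamiltonian diffeomorphisms with a single fixed point. These examples leave the weakest case of the conjecture untouched, because a Hamiltonian equation always has a one-periodic solution \cite{FO,LT}. That case is the following question.

\smallskip
{\it If (\ref{eq:lham}) has no one-periodic solution, must $M$ carry a closed $1$-form without zeros?}
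\smallskip

By Tischler's theorem \cite{Ti} this asks whether $M$ must fiber over the circle. The answer is yes for time independent equations and for $C^1$-small ones. We show that in general it is no.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $n\ge7$ there is a closed connected symplectic manifold $(M^{2n},\om)$ such that
\begin{enumerate}
\item every closed $1$-form on $M$ has a zero;
\item there is a locally Hamiltonian equation on $M$ with no one-periodic solution, contractible or not.
\end{enumerate}
The flow $\varphi_t$, $0\le t\le1$, of the equation can be chosen arbitrarily $C^0$-close to the identity.
\end{theorem}

An equation without one-periodic solutions is nondegenerate, so both the degenerate and the nondegenerate form of the conjecture fail. Assertion (1) covers all cohomology classes, so the failure does not depend on the isotopy chosen to reach $\varphi_1$.

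To say what replaces fibering, we need the Novikov rings $\La^\pm$ of a group $G$ with a homomorphism $\xi:G\to\R$. These are the completions of $\Z[G]$ in the directions $\pm\xi$, see section \ref{sec:nov}. For $G=\pi_1(M)$ we call $H_*(M;\La^+)$ the {\it Novikov homology} of $\xi$. The fibering problem has the following solution.

\begin{proposition}[\cite{Fa,La}]\label{prop:farrell}
On a closed manifold of dimension at least $6$, a nonzero integral class $\xi$ contains a closed $1$-form without zeros if and only if its Novikov homology vanishes, the associated Whitehead torsion vanishes, and $\ker\xi\subset\pi_1(M)$ is finitely presented.
\end{proposition}

It is the last condition that locally Hamiltonian equations fail to detect.

\begin{definition}
A nonzero class $\xi\in H^1(M,\R)$ is {\it displacing} if there are equations (\ref{eq:lham}) without one-periodic solutions whose Calabi invariants are positive multiples of $\xi$ and whose flows $\varphi_t$, $0\le t\le1$, are arbitrarily $C^0$-close to the identity.
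\end{definition}

\begin{theorem}\label{thm:groups}
Let $G$ be a finitely presented group and $\xi:G\to\R$ a nonzero homomorphism. The following are equivalent.
\begin{enumerate}
\item[(a)] $H_1(G;\La^\pm)=H_2(G;\La^\pm)=0$ for both signs.
\item[(b)] $G$ is the fundamental group of a closed symplectic $6$-manifold on which the Novikov homology of $\xi$ vanishes.
\item[(c)] $G$ is the fundamental group of a closed symplectic manifold on which $\xi$ is displacing.
\end{enumerate}
In {\rm(c)} the manifold can be taken of dimension $14$.
\end{theorem}

If $\xi$ is integral, (a) says that $\ker\xi$ is of type $FP_2$, by theorems of Bieri--Renz and Sikorav (see \cite{FGS}). Bestvina and Brady \cite{BB} showed that this is weaker than finite presentability. For an individual manifold we obtain a stable criterion.

\begin{theorem}\label{thm:stable}
There is a simply connected projective manifold $P$ with the following property. A nonzero class $\xi$ on a closed connected symplectic manifold $M$ is displacing on $M\times P$ if and only if its Novikov homology on $M$ vanishes.
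\end{theorem}

\begin{remark}
Sikorav \cite{Si1,Si2} studied the analogous displacement problem for the zero section of a cotangent bundle. The necessity of the homological conditions above is essentially due to him. Damian \cite{Da1} brought the Bestvina--Brady groups into the fibering problem for smooth manifolds. It is also known that adding a quadratic form to a function can remove obstructions coming from the fundamental group \cite{EG,Da2}. The new difficulty in our problem is that the closed manifold itself must be symplectic. Gompf's manifolds with prescribed fundamental group \cite{Go} have large Novikov homology, and the smooth surgeries that would kill it are not symplectic operations.
\end{remark}

We overcome this difficulty as follows. We write $G$ as a pushout of two surface groups along a third one, and realize the pushout by symplectic sums. We do this in a family over a torus, with monodromies that move every Novikov homology class far along $\xi$. The homology of the total space then vanishes. For the third surface such a monodromy exists for a purely homological reason, namely $H_2(G;\La^\pm)=0$. One more sum kills the fundamental group of the torus. Next we cancel all zeros of a closed $1$-form on $M\times\C^4$. Finally we insert the flow of this form into $M\times(S^2)^4$, near the fixed points of a twist map of $(S^2)^4$. Modifications of a Hamiltonian map near its fixed set are also used in \cite{OA1,OA2,JY}.

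Section \ref{sec:nov} contains the algebra, and section \ref{sec:six} the construction of the $6$-manifolds. In section \ref{sec:eq} we produce the equations. The three theorems are deduced in section \ref{sec:main}, and section \ref{sec:concl} lists some open problems.

\section{Novikov homology and hyperbolic automorphisms}\label{sec:nov}

\subsection{Acyclic spaces}
Let $\Gamma$ be a group and $\xi:\Gamma\to\R$ a nonzero homomorphism. The ring $\La^+_\Gamma$ consists of the formal sums $\sum n_gg$, $n_g\in\Z$, having only finitely many nonzero terms with $\xi(g)<c$ for each $c\in\R$. The valuation $\val$ of such a sum is the least value of $\xi$ on its support. Replacing $\xi$ by $-\xi$ we obtain $\La^-_\Gamma$. The group ring is dense in each of the two rings. A matrix is {\it positive} if all its entries have positive valuation. If $A$ is a positive square matrix, then $1-A$ is invertible. In particular $g-1$ is a unit in both rings when $\xi(g)\ne0$.

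Let $X$ be a space, or a pair, homotopy equivalent to a finite complex and equipped with a homomorphism $\pi_1(X)\to\Gamma$. It has a finite free chain complex $C_*(X)$ of left $\Z[\Gamma]$-modules. We call $X$ {\it acyclic} if both complexes $\La^\pm_\Gamma\otimes_{\Z[\Gamma]}C_*(X)$ are acyclic. They are then contractible. Hence acyclicity is preserved by composition with a homomorphism $\Gamma\to\Gamma'$ through which $\xi$ factors.

\begin{lemma}\label{lem:acyc}
(i) Let a compact manifold $X$ fiber over $S^1$. If $\pi_1(X)\to\Gamma$ factors through $\pi_1(S^1)$ and the generator goes to an element $g$ with $\xi(g)\neq0$, then $X$ is acyclic.

(ii) Let $X$ be acyclic and let $X'\to X$ be a bundle with compact fiber. If $\pi_1(X)$ acts on the homology of the fiber through $\Gamma$, then $X'$ is acyclic for the induced homomorphism.

(iii) The boundary of an acyclic compact oriented manifold is acyclic. For a closed oriented manifold, vanishing for one sign implies vanishing for the other.

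(iv) Removing from an acyclic manifold a tubular neighborhood of an acyclic closed submanifold with trivial normal bundle leaves an acyclic manifold, and the new boundary is acyclic. A union of acyclic manifolds along acyclic boundary components is acyclic.
\end{lemma}

\begin{proof}
In (i) the maps in the Wang sequence have the form $1-g\otimes A$, where $A$ is an automorphism of a finitely generated abelian group. They are invertible. In (ii) let $H$ be a homology group of the fiber. The map $g\otimes m\mapsto g\otimes gm$ identifies the local system $\La^\pm_\Gamma\otimes H$ with the one in which $\Gamma$ acts trivially on $H$. So the $E^2$-term of the Serre spectral sequence vanishes. Assertion (iii) is Poincar\'e--Lefschetz duality, since $g\mapsto g^{-1}$ exchanges the two rings. Assertion (iv) follows from the Mayer--Vietoris sequence.
\end{proof}

\subsection{Hyperbolic automorphisms}
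From now on $G$ is finitely presented, $\xi:G\to\R$ is nonzero, and $\La^\pm:=\La^\pm_G$. Fix $q\in G$ with $\xi(q)>0$. Put $\hat G:=G\times\Z$, denote the generator of the second factor by $s$, extend $\xi$ by $\xi(s)=0$, and put $\hat\La^\pm:=\La^\pm_{\hat G}$.

A {\it marked group} is a finitely generated group $\Pi$ with an epimorphism $\rho:\Pi\to G$ and a chosen preimage of $q$, again denoted by $q$. Homomorphisms of marked groups preserve $\rho$ and $q$. Let $I^\pm(\Pi)$ be the left $\La^\pm$-module generated by symbols $dx$, $x\in\Pi$, subject to
$$d(xy)=dx+\rho(x)\,dy,\qquad dq=0.$$
We use three standard facts of Fox calculus.
\begin{itemize}
\item $I^\pm(\Pi)\cong H_1(\Pi;\La^\pm)$ naturally. Indeed, without the relation $dq=0$ the group $H_1$ is the kernel of $dx\mapsto\rho(x)-1$, and this map is split by $dq$ because $q-1$ is a unit.
\item If $\Pi$ is free on $q,x_1,\dots,x_m$, then $I^\pm(\Pi)$ is free on the $dx_i$.
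\item If $\Pi_0\to\Pi$ is onto with kernel $R$, then the kernel of $I^\pm(\Pi_0)\to I^\pm(\Pi)$ is generated by $dR:=\{dr\,|\,r\in R\}$. The set $dR$ is a $\Z[G]$-module, because $d(rr')=dr+dr'$ and $d(xrx^{-1})=\rho(x)dr$. So it is dense in this kernel.
\end{itemize}

\begin{definition}
An automorphism $\eta$ of a marked group $\Pi$ is {\it hyperbolic} if $s-\eta$ is invertible on $\hat\La^\pm\otimes_{\La^\pm}I^\pm(\Pi)$ for both signs.
\end{definition}

Applying the ring automorphism $s\mapsto s^{-1}$, we see that $s^{-1}-\eta$ is then invertible as well. The homomorphism $\rho$ extends to $\Pi\rtimes_\eta\Z\to\hat G$, the generator of $\Z$ going to $s$. If $\Pi$ is free, the Wang sequence shows that $\eta$ is hyperbolic if and only if the classifying space of $\Pi\rtimes_\eta\Z$ is acyclic.

\begin{proposition}\label{prop:lift}
Let $\eta$ be a hyperbolic automorphism of a marked group $\Pi$. Assume that for each sign $I^\pm(\Pi)$ has a finite, possibly empty, basis consisting of elements $dx$, $x\in\Pi$. Then there are
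\begin{enumerate}
\item a closed oriented surface $\Sigma$ and a nonseparating simple closed curve $q_0\subset\Sigma$ through the base point,
\item an orientation preserving diffeomorphism $h$ of $\Sigma$ equal to the identity on an annulus around $q_0$,
\item an epimorphism $\pi:\pi_1(\Sigma)\to\Pi$ with $\pi(q_0)=q$ and $\pi h_*=\eta\pi$,
\end{enumerate}
such that the mapping torus of $h$ is acyclic for the resulting homomorphism to $\hat G$.
\end{proposition}

\begin{proof}
We first lift $\eta$ to a hyperbolic automorphism of a free group. Choose generators $q,x_1,\dots,x_m$ of $\Pi$, $m\ge1$, which include the elements giving the two bases. Let $F_0$ be the free group on $q,b_1,\dots,b_m$. Map it to $\Pi$ by $b_i\mapsto x_i$, and let $R$ be the kernel. Choose $U_i\in F_0$ mapping to $\eta^{-1}(x_i)\,x_i^{-1}\,\eta(x_i)$. On $F:=F_0*\langle a_1,\dots,a_m\rangle$ define
\begin{equation}\label{eq:nu}
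\nu(q)=q,\qquad\nu(a_i)=b_i,\qquad\nu(b_i)=b_i\,a_i^{-1}\,U_i .
\end{equation}
This is an automorphism. It covers $\eta$ under the epimorphism $F\to\Pi$ given by $a_i\mapsto\eta^{-1}(x_i)$. We have
$$(s-\nu)da_i=s\,da_i-db_i,\qquad(s-\nu)db_i=(s-1)db_i+da_i-dU_i .$$
Eliminating the $da_i$, we see that $\nu$ is hyperbolic if and only if the endomorphism
$$T:db_i\mapsto(s-1+s^{-1})\,db_i-dU_i$$
of $\hat\La^\pm\otimes I^\pm(F_0)$ is invertible for both signs.

Let $J^\pm$ be the kernel of $I^\pm(F_0)\to I^\pm(\Pi)$. It is a direct summand. The image of $dU_i$ in $I^\pm(\Pi)$ is $(\eta^{-1}-1+\eta)dx_i$. Hence $T$ preserves $\hat\La^\pm\otimes J^\pm$, and on the quotient it induces
$$s+s^{-1}-\eta-\eta^{-1}=(s-\eta)(\eta-s^{-1})\eta^{-1},$$
which is invertible. It remains to make $T$ invertible on $\hat\La^\pm\otimes J^\pm$. For this we may multiply each $U_i$ by an element of $R$.

Consider the sign $+$, and number the generators so that $dx_1,\dots,dx_p$ is a basis of $I^+(\Pi)$. Then $J^+$ has a basis
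$$v_j=db_j-\sum_{i\le p}c_{ji}\,db_i,\qquad j>p,\quad c_{ji}\in\La^+.$$
By density there are $r_j^+\in R$, $j>p$, such that the matrix of the $dr^+_j$ in this basis is $1-A$ with $A$ positive. Put $r_i^+:=1$ for $i\le p$. Define $r_i^-\in R$ in the same way for the other sign, and replace $U_i$ by
$$(q^{-k}r_i^+q^{k})\,(q^{k}r_i^-q^{-k})\,U_i .$$
This adds $q^{-k}dr_i^++q^kdr_i^-$ to $dU_i$. In the basis $v_j$, the matrix of $T$ on $\hat\La^+\otimes J^+$ becomes $-q^{-k}(1-A)+A_k$, where the valuations of the entries of $A_k$ are bounded below independently of $k\ge0$. This matrix is invertible for large $k$. The same argument applies to the sign $-$, with $q^{-1}$ in place of $q$. So $\nu$ is hyperbolic for large $k$.

Now realize $F$ as the fundamental group of a $3$-dimensional handlebody. Start from a solid torus with a longitude $q_0$ representing $q$, and attach $1$-handles for the $a_i$ and $b_i$ away from an annulus around $q_0$. By (\ref{eq:nu}), $\nu$ is a product of permutations and inversions of the generators $a_i,b_i$, and of multiplications of one of them by another generator or its inverse. These moves are realized by exchanging, twisting and sliding the $1$-handles. All of them can be done by orientation preserving diffeomorphisms fixing the annulus pointwise. The mapping torus of the resulting diffeomorphism is an acyclic compact oriented $4$-manifold. Its boundary is acyclic by Lemma \ref{lem:acyc}(iii). We take for $\Sigma$ the boundary of the handlebody.
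\end{proof}

\section{Symplectic $6$-manifolds with vanishing Novikov homology}\label{sec:six}

In this section we prove the following.

\begin{theorem}\label{thm:six}
Assume that $H_1(G;\La^\pm)=H_2(G;\La^\pm)=0$. Then there is a closed connected symplectic $6$-manifold $M$ with $\pi_1(M)=G$ which is a union
$$M=(M_1\times S^1)\cup(M_2\times S^1)$$
along the common boundary, where both circle factors are contractible in $M$, and $M_1$ and $(M_2,\p M_2)$ are acyclic. In particular $M$ is acyclic.
\end{theorem}

We recall Gompf's symplectic sum \cite[Theorem 1.4]{Go}. Let a closed manifold $V$ be embedded in two manifolds, in codimension two and with trivialized normal bundles. Their {\it sum} along $V$ is obtained by removing tubular neighborhoods and gluing the boundaries $V\times S^1$ by $(v,\vartheta)\mapsto(v,-\vartheta)$. Suppose that the two manifolds are symplectic, the normal orientations are the symplectic ones, and the two forms induced on $V$ are joined by a path of cohomologous symplectic forms. Then, by the theorems of Moser and Gompf, the sum has a symplectic form which agrees with the given ones outside small neighborhoods of $V$.

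\begin{proof}[Proof of Theorem \ref{thm:six}]
The proof has six steps. In Steps 1--5 acyclicity refers to $\hat G$.

\smallskip
\underline{Step 1}. We construct a surface bundle $Y$ and a marked group $D$.

Since $I^\pm(G)=0$, Proposition \ref{prop:lift} applies to the identity of $G$. Let $\Sigma$, $q_0$, $h$ be the result, and let $Y\to S^1$ be the mapping torus, with base coordinate $s\in\R/\Z$. It is acyclic. It contains the product of an annulus $q_0\times[-1,1]$ with $S^1$. Identify $q_0$ with $\R/\Z$, and consider in this product the disjoint torus and two sections
$$\tau:=q_0\times\{0\}\times S^1,\qquad\sigma(s):=(s,\tfrac12,s),\qquad\sigma'(s):=(s,-\tfrac12,s).$$
Both sections represent $qs\in\hat G$, so they are acyclic. Hence $Y^\circ:=Y\setminus\sigma$ is acyclic. It is a bundle over $S^1$ whose fiber is a punctured surface, and its monodromy is the identity near $q_0$. So the monodromy acts hyperbolically on the fundamental group $F$ of this fiber, which is free and has $q_0$ as a member of a basis.

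Let $\tilde Y\to Y^\circ$ be the circle bundle of unit vectors tangent to the fibers. It will serve to trivialize normal bundles. It is aspherical, and $\pi_1(\tilde Y)=\tilde F\rtimes\Z$ with $\tilde F\cong F\times\Z$. Mark $\tilde F$ by the tangent lift of $q_0$, which is fixed by the monodromy $\tilde h$. The central generator $c$ has $\rho(c)=1$ and commutes with $q$, so $(q-1)dc=0$ and $dc=0$. Therefore $I^\pm(\tilde F)=I^\pm(F)$. This module has a basis $dy_1,\dots,dy_p$ with $y_i\in\tilde F$, and $\tilde h$ is hyperbolic.

Let $R$ be the kernel of $\rho:\tilde F\to G$, and form the fiber product
$$D:=\{(x,y)\in\tilde F\times\tilde F\,|\,\rho(x)=\rho(y)\},$$
marked by $(q,q)$. It is the semidirect product of $R\times1$ and the diagonal. It is finitely generated, because $R$ is finitely normally generated. Put $\eta:=\tilde h\times\tilde h$.

\begin{lemma}\label{lem:D}
The pair $(D,\eta)$ satisfies the hypotheses of Proposition \ref{prop:lift}.
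\end{lemma}

\begin{proof}
The exact sequence
$$H_2(G;\La^\pm)\to\La^\pm\otimes_{\Z[G]}R^{ab}\to H_1(\tilde F;\La^\pm)\to H_1(G;\La^\pm)$$
and our assumption on $G$ show that the middle arrow is an isomorphism. The corresponding sequence for the split extension $R\times1\to D\to\tilde F$ gives
$$H_1(D;\La^\pm)=(\La^\pm\otimes_{\Z[G]}R^{ab})\oplus H_1(\tilde F;\La^\pm).$$
Hence the two projections induce an isomorphism $I^\pm(D)\cong I^\pm(\tilde F)\oplus I^\pm(\tilde F)$, and $\eta$ is hyperbolic. Fix a sign. The set $dR$ is dense in $I^\pm(\tilde F)$. If $r_i\in R$ are chosen with $dr_i$ close to $dy_i$, then the $dr_i$ form a basis. The elements $(y_i,y_i)$ and $(r_i,1)$ then give a basis of $I^\pm(D)$.
\end{proof}

\underline{Step 2}. We construct a second surface bundle $N$ and two maps $N\to Y^\circ$.

Proposition \ref{prop:lift}, applied to $(D,\eta)$, gives an acyclic surface bundle $N'\to S^1$ and an epimorphism $\pi_1(N')\to D\rtimes_\eta\Z$. The two projections to $\tilde F\rtimes\Z$ are induced by maps $N'\to\tilde Y$. By the homotopy lifting property we may assume that they cover the identity of $S^1$. Choose a section $\gamma$ of $N'$ whose class maps to $(q,q)s$. Its image in $Y^\circ$ under the first map is homotopic to $\sigma'$. After a fiberwise homotopy of that map we may assume that it equals $\sigma'$.

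Replace a tubular neighborhood $D^2\times S^1$ of $\gamma$ by $T_0\times S^1$, where $T_0$ is a torus with one hole. The result is a bundle $N\to S^1$ whose fiber $S$ has genus at least $2$. There is a smooth fiber preserving map $N\to N'$ which collapses $T_1\times S^1$ onto $\gamma$, where $T_1$ is $T_0$ minus a collar. It is onto on $\pi_1$. By Lemma \ref{lem:acyc}(i),(iv), $N$ is acyclic. Composing, we obtain smooth maps $f_1,f_2:N\to Y^\circ$ over $S^1$ with these properties:
\begin{enumerate}
\item[(N1)] both lift to $\tilde Y$, so the pullbacks of the vertical tangent bundle of $Y$ are trivial;
\item[(N2)] the image of $(f_1,f_2):\pi_1(N)\to\pi_1(Y)\times\pi_1(Y)$ is the fiber product over $\hat G$, and each $f_i$ maps $\pi_1(S)$ onto $F$;
\item[(N3)] $f_1(T_1\times S^1)=\sigma'$.
\end{enumerate}

\underline{Step 3}. We embed $N$ in a manifold $C$ which kills $\pi_1(S)$.

There is a Lefschetz fibration $p:W\to S^2$ with fiber $S$ whose vanishing cycles normally generate $\pi_1(S)$ and whose monodromy group is the whole mapping class group. Indeed, if $S$ has genus $g$, the Dehn twists about a chain of $2g$ curves satisfy $(t_1\cdots t_{2g})^{4g+2}=1$, and these curves normally generate $\pi_1(S)$. Finitely many twists about nonseparating curves generate the mapping class group, and each of them occurs in a conjugate of this relation. The product of these conjugates defines $W$. By \cite[Theorem 10.2.18]{GS}, $W$ has a symplectic form $\om_W$ which is positive on the regular fibers.

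Choose a loop $\ell$ of regular values whose monodromy is that of $N$. Then
$$\{(w,s)\,|\,p(w)=\ell(s)\}\subset C:=W\times S^1$$
is a copy of $N$ with trivial normal bundle. Its complement fibers over $S^1$. The fiber is $W$ minus a regular fiber, which is simply connected. Let $\Om_N$ be the restriction of $\om_W$ to $N$. It is closed and positive on the fibers.

\smallskip
\underline{Step 4}. We construct an acyclic $5$-manifold $Z$ with $\pi_1(Z)=\hat G$.

Let $X:=Y\times_{S^1}N$, a bundle over $S^1$ with fiber $\Sigma\times S$. It contains three copies of $N$: the graph $N_0$ of the map $N\to S^1\stackrel{\sigma}{\to}Y$, and the graphs $N_1,N_2$ of $f_1,f_2$. The first is disjoint from the other two. All three have trivial normal bundles, by (N1). Take two copies $X_1,X_2$ of $X$. Sum each of them with a copy of $C$ along $N_0$, and call the results $X_1',X_2'$. Let $Z$ be the sum of $X'_1$ and $X_2'$ along $N_1\subset X_1'$ and $N_2\subset X'_2$.

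By Step 3 and van Kampen's theorem, the sum with $C$ adds no generators and kills exactly the meridian of $N_0$ and the subgroup $\pi_1(S)$. Since $\pi_1(X)=(\pi_1(\Sigma)\times\pi_1(S))\rtimes\Z$, we obtain $\pi_1(X_i')=\pi_1(Y)$.

We claim that the meridian of $N_i$ is trivial in $\pi_1(X_i'\setminus N_i)$. In one fiber $\Sigma\times S$, the complement of $N_0\cup N_i$ is a bundle over $S$ with fiber a twice punctured $\Sigma$. A push-off of $N_0$ is a section of this bundle. By (N2) there is $v\in\pi_1(S)$ with $f_i(v)=q_0$. Through the section, $v$ acts on the fundamental group of the twice punctured surface by pushing the second puncture around a nonseparating simple closed curve. This push multiplies a loop crossing the curve once by a conjugate of the meridian or of its inverse. Since $v$ becomes trivial after the sum with $C$, so does the meridian.

Thus $\pi_1(X_i'\setminus N_i)=\pi_1(Y)$, and $\pi_1(Z)$ is the pushout of $f_1,f_2:\pi_1(N)\to\pi_1(Y)$. Apply (N2). The diagonal elements identify the two copies of $\pi_1(Y)$, and the elements $(r,1)$ kill the kernel of $\pi_1(Y)\to\hat G$. Therefore $\pi_1(Z)=\hat G$.

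Each $X_i$ is acyclic by Lemma \ref{lem:acyc}(ii), applied to $X\to Y$. The manifolds $N_0$ and $C$ are acyclic by Lemma \ref{lem:acyc}(i), since their base circle maps to $qs$. The manifolds $N_1$ and $N_2$ are acyclic by Step 2. By Lemma \ref{lem:acyc}(iv), $Z$ is acyclic.

\smallskip
\underline{Step 5}. We construct a symplectic form on $Z\times S^1$ and a symplectic $4$-torus in it.

If a closed $2$-form $\Om$ on a bundle over $S^1$ is nondegenerate on the fibers, then $\Om+\lambda\,ds\wedge du$ is a symplectic form on the product of the bundle with a circle $\R/\Z\ni u$, for every $\lambda>0$. When the fibers are oriented surfaces, the forms $\Om$ which are positive on the fibers form a convex set.

By Thurston's argument \cite{Th} there is a closed $2$-form $\Om_Y$ on $Y$ which is positive on the fibers and Poincar\'e dual to $\sigma$. It is exact on $Y^\circ$. The form $\Om_Y+K\Om_N$ on $X$ is nondegenerate on the fibers for all $K>0$. Its restrictions to $N_0,N_1,N_2$ are cohomologous to $K\Om_N$. Fix $K$ so large that these restrictions are positive on the fibers. On $C$ we use $K\om_W$.

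We perturb the form on $X_1$, following Gompf's device for Lagrangian tori \cite{Go}. Let $\beta$ be a nonseparating simple closed curve in the interior of $T_1$, and put
$$T:=\tau\times_{S^1}(\beta\times S^1)\cong q_0\times\beta\times S^1\subset X_1,$$
with coordinates $x,y,s\in\R/\Z$. By (N3), this $3$-torus is disjoint from $N_0$ and $N_1$. Its normal bundle is trivial. The class $\xi-\xi(q)[ds]\in H^1(Y,\R)$ vanishes on $\sigma$ and $\sigma'$. So it has a representative $\alpha_Y$ which vanishes near $\sigma\cup\sigma'$ and restricts to $\xi(q)(dx-ds)$ on $\tau$. Let $\alpha_N$ be a closed $1$-form on $N$, pulled back from $T_1$ and supported in the interior of $T_1\times S^1$, which restricts to $dy$ on $\beta$. For small $\eps>0$ the form
$$\Om:=\Om_Y+K\Om_N+\eps\,\alpha_Y\wedge\alpha_N$$
on $X_1$ is still nondegenerate on the fibers. The last term restricts to zero on $N_0$ and, by (N3), on $N_1$. On the fibers $q_0\times\beta$ of $T$ the form $\Om$ equals $\eps\xi(q)\,dx\wedge dy$. Its integral over the $(x,s)$-torus is $\int_\tau\Om_Y=0$. Hence $\Om|_T$ is cohomologous to
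$$A_1\,dx\wedge dy+A_2\,ds\wedge dy,\qquad A_1>0 .$$
Put $\lambda:=|A_2|$ if $A_2\ne0$, and $\lambda:=1$ otherwise.

Multiply all four pieces by $S^1$ and add $\lambda\,ds\wedge du$ to their forms. By the convexity noted above, all three sums of Step 4, multiplied by $S^1$, are symplectic sums. So $Z\times S^1$ is symplectic, and it contains the symplectic torus $T\times S^1$. By convexity again, the form on this torus is joined through cohomologous symplectic forms to the product form
\begin{equation}\label{eq:prod}
A_1\,dx\wedge dy+\lambda\,ds\wedge du',\qquad u':=u+(A_2/\lambda)\,y .
\end{equation}
Since $A_2/\lambda\in\{0,\pm1\}$, the functions $x,y,s,u'$ are coordinates on the torus.

\smallskip
\underline{Step 6}. We kill $s$ and $u$.

The rational elliptic surface $E(1)$ contains a symplectic torus $T'$ with trivial normal bundle and simply connected complement \cite{Go}. Scale it so that $T'$ has area $\lambda$. By (\ref{eq:prod}) we can form the symplectic sum $M$ of $Z\times S^1$ and $T^2\times E(1)$ along $T\times S^1\cong T^2\times T'$. Here $(x,y)$ are the coordinates on $T^2$, and $(s,u')$ those on $T'$.

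The sum adds no generators to the fundamental group. It kills exactly the meridian and the two circles of $T'$. These circles represent $s$ and $u$ in $\pi_1(Z\times S^1)=G\times\langle s\rangle\times\langle u\rangle$. Hence $\pi_1(M)=G$.

The $x$-circle of $T^2$ represents $q$. The $y$-circle is the product of $\beta\in\pi_1(S)$ and a power of $u$, so it is contractible in $M$. Let $M_1$ be the complement of a tubular neighborhood of $T$ in $Z$. Let $M_2$ be the product of the $x$-circle and the complement of a tubular neighborhood of $T'$ in $E(1)$. Then $M=(M_1\times S^1)\cup(M_2\times S^1)$, with the $u$-circle and the $y$-circle as second factors. With respect to $G$, the manifolds $T$, $M_2$ and $\p M_2$ are acyclic by Lemma \ref{lem:acyc}(i), since they fiber over the $x$-circle. The manifold $Z$ is acyclic by Step 4, so $M_1$ is acyclic by Lemma \ref{lem:acyc}(iv). This proves Theorem \ref{thm:six}.
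\end{proof}

\section{Equations without one-periodic solutions}\label{sec:eq}

In this section $M$ is a closed connected manifold with $\pi_1(M)=G$, and $\theta$ is a closed $1$-form in the class $\xi\ne0$. Valuations refer to $\La^+$. On $\C^4$ we put
$$Q(z):=\pi(|z_1|^2+|z_2|^2-|z_3|^2-|z_4|^2).$$

\subsection{Matched complexes}
We consider finite free $\Z[G]$-complexes with a chosen basis, in degrees between $0$ and $\dim M$. Such a complex is {\it matched} if its basis is divided into pairs $(p_i,p_i')$, $\deg p_i=\deg p'_i+1$, so that the coefficients of the $p_l'$ in the $\p p_i$ form a matrix $1-A$ with $A$ positive. It is {\it matchable} if it becomes matched after finitely many of the following operations:
\begin{itemize}
\item adding a multiple of one basis element to another of the same degree;
\item multiplying a basis element by $\pm g$, $g\in G$;
\item adding a summand $\Z[G]\stackrel{1}{\to}\Z[G]$.
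\end{itemize}

\begin{lemma}\label{lem:match}
(i) If a subcomplex spanned by a part of the basis is matchable, and the quotient is matchable, then so is the whole complex.

(ii) If $\La^+\otimes C$ is acyclic, then $C\oplus C[1]$ is matchable. Here $C[j]$ is $C$ with degrees raised by $j$.
\end{lemma}

\begin{proof}
(i) We may assume that the subcomplex and the quotient are matched. The matrix in question is then block triangular, with diagonal blocks of the required form. Multiply all basis elements of the subcomplex by $q^{-k}$. This conjugates one diagonal block by $q^k$, and it makes the off-diagonal block positive if $k$ is large.

(ii) Approximating a contraction of $\La^+\otimes C$, we find a $\Z[G]$-linear map $k$ of degree one with $\p k+k\p=1-A$, where $A$ is positive. The differential of $C\oplus C[1]$ is $\p(x,y)=(\p x,-\p y)$. For each basis element $x$ of $C$ put $p':=(x,0)$ and $p:=(kx,x)$. This is a triangular change of basis, and
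$$\p(kx,x)=((1-A)x,0)-(k\p x,\p x).$$
The last term is a combination of the elements $p$, so the new basis is matched.
\end{proof}

\subsection{Cancellation of zeros}
We use Morse's cancellation theorem in the local form proved in \cite{Lau}. Let $f$ be a Morse function with a descending pseudo-gradient, and let $p,p'$ be critical points. Suppose that $W^u(p)$ and $W^s(p')$ meet transversely in a single orbit, and that for some $\delta>0$ all other orbits in $W^u(p)$ cross the level $f(p')-\delta$. Let $U$ be a neighborhood of the closure of $W^u(p)\cap\{f\ge f(p')-\delta\}$. Then $f$ can be changed on a compact subset of $U$ so that $p$ and $p'$ disappear and no new critical point appears. The proof takes place in $U$, so it applies on any manifold as long as this closure is compact. The use of such cancellations for closed $1$-forms goes back to Latour \cite{La}.

\begin{proposition}\label{prop:form}
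Assume that $M$ has a Morse function whose complex over $\Z[G]$ is matchable. Then there are $\eps>0$ and a compactly supported function $w$ on $M\times\C^4$ such that $\eps\theta+dQ+dw$ has no zeros.
\end{proposition}

\begin{proof}
Put $E:=M\times\C^4$. Let $m$ be the given function, and let $\chi$ be a cut-off function equal to $1$ near $0\in\C^4$. For small $\delta_0>0$, the Morse complex of $F:=Q+\delta_0\chi m$ is that of $m$ with degrees raised by $4$.

We modify $F$ and its descending pseudo-gradient $X$, keeping them equal to $Q$ and $-\nabla Q$ outside a compact set, and keeping all indices between $4$ and $\dim E-4$. A very low level of $F$ is $M\times S^3\times\R^4$. By the restriction on the indices, every regular level has fundamental group $G$. So the operations in the proof of the $s$-cobordism theorem \cite{Ke} are available, and each has compact support. By births and handle slides we make the complex matched, with basis given by lifts $\tilde p_i,\tilde p_i'$ of the critical points to the universal covering $\tilde E$.

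Next we rearrange the critical values in the order of the index. Among the points of a given index we put all the $p_i$ on one level, and all the $p_l'$ on a higher level. Then $F(p_i')$ is the first critical value below $F(p_i)$. In a level between these two, the attaching spheres and the belt spheres have dimension at least $4$. So Whitney's trick removes all pairs of connecting orbits whose contributions to the differential cancel. We obtain:

\smallskip
$(*)$ there is exactly one orbit $\ell_i$ from $\tilde p_i$ to $\tilde p_i'$, and it is transverse. There are finitely many other orbits from $\tilde p_i$ to critical points on the level $F(p_i')$, and each ends at a point $g\tilde p_l'$ with $\xi(g)>0$.
\smallskip

Add a compactly supported exact form to $\theta$ on $E$, so that the result $\theta'$ vanishes near the critical points and has a primitive $h^\theta$ on $\tilde E$ vanishing at all $\tilde p_i,\tilde p'_i$. Outside a compact set $\theta'(X)=0$. Hence $|\theta'(X)|\le C_0|dF(X)|$ for some constant $C_0$. Put $f:=F-\eps h^\theta$. For small $\eps$, the field $X$ is a pseudo-gradient of $f$, and along any orbit $f$ drops by at least $1-C_0\eps$ times the drop of $F$.

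Along $\ell_i$ the function $f$ drops by $\Delta_i:=F(p_i)-F(p_i')$. Along the other orbits in $(*)$ it drops by $\Delta_i+\eps\xi(g)>\Delta_i$. Along any remaining orbit from $\tilde p_i$, the function $F$ reaches a lower critical value or tends to $-\infty$. So, for small $\eps$, there is $\delta>0$ such that every orbit in $W^u(\tilde p_i)$ except $\ell_i$ crosses the level $f(\tilde p_i')-\delta$. We also take $\delta$ smaller than the drop of $f$ along every nonconstant orbit from $\tilde p_i'$.

By compactness for broken orbits, the closure $K_i$ of $W^u(\tilde p_i)\cap\{f\ge f(\tilde p_i')-\delta\}$ is a compact subset of $W^u(\tilde p_i)\cup W^u(\tilde p_i')$. Unstable manifolds of distinct critical points are disjoint. So the sets $gK_i$, for all $g\in G$ and all $i$, are pairwise disjoint. Hence the $K_i$ have disjoint neighborhoods $U_i$ whose union projects injectively to $E$. We apply the cancellation theorem in each $U_i$ and project to $E$. This changes $dF-\eps\theta'$, by the differential of a compactly supported function, into a form without zeros. That form is $dQ-\eps\theta+dw_1$ with $w_1$ compactly supported. It remains to multiply it by $-1$ and to exchange $(z_1,z_2)$ with $(z_3,z_4)$.
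\end{proof}

\subsection{Construction of the equation}

\begin{proposition}\label{prop:dyn}
Let $(M,\om)$ be symplectic, and assume that $\eps\theta+dQ+dw$ has no zeros on $M\times\C^4$, where $\eps>0$ and $w$ has compact support. Then $\xi$ is displacing on $M\times(S^2)^4$.
\end{proposition}

\begin{proof}
Let $B(r)\subset\C^4$ be the ball of radius $r$, and let $w$ be supported in $M\times B(r_0)$. For $0<\mu\le1$ put $w_\mu(x,z):=\mu^2w(x,z/\mu)$ and
$$V^0_\mu:=L_\om^{-1}(\mu^2\eps\theta+dQ),\qquad V_\mu:=L_\om^{-1}(\mu^2\eps\theta+dQ+dw_\mu),$$
using the product symplectic form. The form defining $V_\mu$ is $\mu^2$ times the pullback of the given form by a dilation. So $V_\mu$ has no zeros. The two fields agree outside $M\times B(\mu r_0)$, and both preserve $M\times B(r)$ for $r\ge\mu r_0$.

The first and second derivatives of $w_\mu$ are bounded uniformly in $\mu$. Therefore, after embedding $M$ in a Euclidean space, we can extend the $V_\mu$ to vector fields with a common Lipschitz constant $L$. By Yorke's theorem \cite{Yo}, a nonconstant periodic orbit of such a field has period at least $2\pi/L$. Fix $0<\kappa<\min(2\pi/L,1/2)$. Then the time-$\kappa$ map of $V_\mu$ has no fixed point, for every $\mu$.

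On $S^2$ consider the Hamiltonian isotopy which rotates each parallel through the angle $2\pi t\varrho$, $0\le t\le1$. Here $\varrho$ is a smooth function of the latitude with values in $[\kappa,1-\kappa]$. It equals $\kappa$ outside a small disk around the south pole, and $1-\kappa$ near that pole. The time-one map $\psi_+$ fixes only the two poles. In rotation invariant Darboux charts at the poles it is the rotation through $2\pi\kappa$ and through $-2\pi(1-\kappa)$, respectively, and these two rotations coincide. So, choosing the sense of rotation suitably, we can assume that near both poles $\psi_+$ is the time-$\kappa$ map of the Hamiltonian $\pi|z|^2$. The map
$$\psi:=\psi_+\times\psi_+\times\psi_+^{-1}\times\psi_+^{-1}$$
of $(S^2)^4$ has $16$ fixed points. They are the centers of disjoint Darboux balls $B_j\cong B(r)$, on each of which $\psi$ is the time-$\kappa$ map of $Q$.

Take $\mu<r/r_0$. Let $\varphi^0$ be the product of $\psi$ and the time-$\kappa$ map of $L_\om^{-1}(\mu^2\eps\theta)$ on $M$. On each $M\times B_j$ it is the time-$\kappa$ map of $V_\mu^0$. Define $\varphi$ to be the time-$\kappa$ map of $V_\mu$ on each $M\times B_j$, and to be $\varphi^0$ elsewhere. The flows of $V_\mu$ and $V^0_\mu$ differ by a Hamiltonian isotopy supported in $M\times B(\mu r_0)$. So $\varphi$ is the endpoint of a symplectic isotopy with Calabi invariant $\kappa\mu^2\eps\xi$. After reparametrization, this isotopy is the flow of an equation (\ref{eq:lham}).

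The map $\varphi$ has no fixed point in $M\times B_j$, by the choice of $\kappa$. It has none elsewhere, because $\psi$ has none outside the $B_j$. Finally, the isotopy is as $C^0$-small as we wish if $\kappa$, the disk around the south pole, and $\mu$ are small. Indeed, the $M$-components of $V_\mu$ and $V^0_\mu$ are $O(\mu^2)$.
\end{proof}

\subsection{The converse}
The next proposition is essentially contained in \cite{Si2}. We include the argument.

\begin{proposition}\label{prop:conv}
If $\xi$ is displacing on a closed symplectic manifold $M$, then $M$ is acyclic.
\end{proposition}

\begin{proof}
Identify a neighborhood of the diagonal in $M\times M$ with a neighborhood of the zero section in $T^*M$. If $\varphi_t$ is sufficiently $C^0$-small, its graphs form a Lagrangian isotopy $L_t\subset T^*M$ starting at the zero section. The manifold $L_1$ misses the zero section, and its Liouville class is $c\xi$ with $c\neq0$. Translating the $L_t$ by closed $1$-forms, we obtain an exact isotopy ending at $L_1-c\theta$. By Sikorav's theorem \cite{Si3,Br}, $L_1-c\theta$ has a generating function $S$ on $E:=M\times\R^k$ which equals a nondegenerate quadratic form $Q_0$ outside a compact set. Then $\alpha:=c\theta+dS$ has no zeros.

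Choose a vector field $X$ equal to $-\nabla Q_0$ outside a compact set, with $\alpha(X)\le-\delta<0$. For large $b$, its forward flow preserves $E^-:=\{Q_0\le-b\}$. The pair $(E,E^-)$ deformation retracts onto $M\times(B^-,\p B^-)$ without changing the $M$-coordinate. Here $B^-$ is a ball in the negative space of $Q_0$. The time-$t$ flow followed by the retraction is a self-map of this finite pair, homotopic to the identity.

Lift this homotopy to the universal covering, and let $h^\theta$ be a primitive of $\theta$. The flow lowers $ch^\theta+S$ by at least $\delta t$. The function $S$ is bounded on $M\times B^-$ and bounded below outside $E^-$. So each point either is mapped into $M\times\p B^-$, or has $ch^\theta$ lowered by at least $\delta t-\mathrm{const}$. Cellular approximation changes $h^\theta$ by a bounded amount. For large $t$ we obtain a chain map $A$ of a shift of $C_*(M)$ which is homotopic to the identity and is positive for one of the rings $\La^\pm$. Over this ring $1-A$ is both invertible and null-homotopic, so the homology vanishes. By Lemma \ref{lem:acyc}(iii), $M$ is acyclic.
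\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:groups} and \ref{thm:stable}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
If $\pi_1(M)=G$, the map $H_i(M;\La^\pm)\to H_i(G;\La^\pm)$ is onto for $i\le2$. Together with Lemma \ref{lem:acyc}(iii) and Proposition \ref{prop:conv}, this shows that each of (b) and (c) implies (a).

Assume (a), and let $M$ be the manifold of Theorem \ref{thm:six}. It satisfies (b). Choose handle decompositions of $M_1$ and $(M_2,\p M_2)$, with complexes $C'$ and $C''$, and multiply them by the decomposition of $S^1$ into two handles. Since the circle factors are contractible in $M$, the complex of the resulting decomposition of $M$ has the subcomplex $C'\oplus C'[1]$ with quotient $C''\oplus C''[1]$. By Lemma \ref{lem:match} it is matchable. By Propositions \ref{prop:form} and \ref{prop:dyn}, $\xi$ is displacing on the $14$-manifold $M\times(S^2)^4$.
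\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be a finite flag complex with $\tilde H_*(L,\Z)=0$ and $\pi_1(L)\ne1$, for example a flag triangulation of a spine of the Poincar\'e homology sphere. Let $G$ be its right-angled Artin group. The generators are the vertices of $L$, and two of them commute when they are adjacent. Let $\xi$ send every generator to $1$, as in \cite{BB}.

The Salvetti complex is a classifying space of $G$. It has one cell $e_\Delta$ for each simplex $\Delta$ of $L$, including the empty one, and
$$\p e_\Delta=\sum_{v\in\Delta}\pm(v-1)\,e_{\Delta\setminus v},$$
with the simplicial signs. For $v\in\Delta$, the elements $v-1$ are commuting units of $\La^\pm$. Dividing $e_\Delta$ by their product turns this complex into the augmented chain complex of $L$ with coefficients in $\La^\pm$. So $H_*(G;\La^\pm)=0$.

By Theorem \ref{thm:groups}, $\xi$ is displacing on a closed symplectic $14$-manifold with fundamental group $G$. Let $M$ be its product with $(S^2)^{n-7}$, and extend the equations trivially. This gives (2) and the last assertion.

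Suppose that $M$ has a closed $1$-form without zeros. After a small perturbation and a rescaling, its class is integral and nonzero on every vertex of $L$. The form then defines a fibration over the circle with compact fiber. So the kernel of its class in $G$ is finitely presented. However, by Meier--Meinert--VanWyk \cite{MMV}, a homomorphism $G\to\Z$ which is nonzero on every vertex has finitely presented kernel only if $L$ is simply connected. This contradiction proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $P_0$ be the blow-up of $\C P^3$ along a smooth plane quartic, and put $P:=P_0\times(S^2)^4$. If $\xi$ is displacing on $M\times P$, then $M\times P$ is acyclic by Proposition \ref{prop:conv}, and so is its retract $M$.

Conversely, let $M$ be acyclic, with Morse complex $C$. The manifold $P_0$ is simply connected. Its homology is free, with Betti numbers $1,0,2,6,2,0,1$. By Smale's theorem \cite{Sm} it has a Morse function with zero differential. So $M\times P_0$ has a Morse complex which is the direct sum of
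$$C\oplus C[3],\quad C[3]\oplus C[6],\quad(C[2]\oplus C[3])^{2},\quad(C[3]\oplus C[4])^{2}.$$
The last two are matchable by Lemma \ref{lem:match}. To the first we add the cone of the identity map $C[1]\to C[1]$, which is a sum of trivial summands after a triangular change of basis. The result has the subcomplex $C\oplus C[1]$ with quotient $C[2]\oplus C[3]$, so it is matchable. The second is a shift of the first. Now apply Propositions \ref{prop:form} and \ref{prop:dyn} to $M\times P_0$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

1. For the Artin group above, Theorem \ref{thm:six} gives a closed symplectic $6$-manifold which has vanishing Novikov homology and does not fiber over the circle. The four spheres are used only to make room for cancellation. We do not know whether this $6$-manifold itself carries an equation without one-periodic solutions. The question of the introduction remains open in dimensions $4$ to $12$.

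2. In Proposition \ref{prop:conv}, and hence in the necessity parts of Theorems \ref{thm:groups} and \ref{thm:stable}, we use that the isotopy is $C^0$-small. We do not treat the necessity of these conditions for large isotopies.

3. We have no control over solutions of higher period. It would be interesting to know whether a symplectic isotopy whose time-one map has no periodic points at all forces $M$ to fiber over the circle.

4. The examples in Theorem \ref{thm:main} contain symplectic spheres. Does the question of the introduction have a positive answer when $M$ is aspherical?

\end{document}
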